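\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fy}{\mathfrak{y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf\Large The Kato Square Root Problem for\\ Matrix Muckenhoupt $A_\infty$ Weights
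\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B37; Secondary 35J70, 46E40, 47A60.
\endgraf {\it Key words and phrases}. Muckenhoupt weight, matrix weight, reducing operator, Kato square root problem, degenerate elliptic system.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract:}\quad
We study how far Kato's square root estimate extends along the scale of scalar and matrix Muckenhoupt weights. We first prove it for elliptic systems on $\R^n$ whose degeneracy is governed by a matrix $\mathscr A_{2,\infty}$ weight that supports a Poincar\'e inequality. This covers every matrix $\mathscr A_2$ weight and every $2$-admissible scalar $A_\infty$ weight. We then show that, for $n\ge3$, the estimate fails for a scalar weight lying in $A_q$ for all $q>2$. Hence the $A_2$ hypothesis of Cruz-Uribe and Rios is optimal in the Muckenhoupt scale. Finally, for $n\ge4$, we show that the estimate can fail when a matrix $\mathscr A_2$ weight acts on the directions of the gradient, even if the weight is diagonal and its constant is arbitrarily close to $1$. The same construction disproves the estimate for the unweighted Neumann problem on general open sets.}
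\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Functions in this article live on $\R^n$ or on an open subset of it, and matrix weights act as multipliers, as in \cite{yyz}.

Muckenhoupt's classes $A_p$ \cite{mu} consist of the weights for which the maximal operator is bounded on weighted $L^p$. Since the work of Fabes, Kenig and Serapioni \cite{fks}, they have also been the standard way to prescribe how an elliptic equation may degenerate. Matrix $A_p$ weights go back to Nazarov, Treil and Volberg \cite{nt,tv,v}, and Volberg \cite{v} found the matrix counterparts $A_{p,\infty}$ of $A_\infty$. These were further characterized by Bu et al.\ \cite{bhyy}. Recently Yang, Yuan and Zeng \cite{yyz} extended them to variable exponents, together with reducing operators, reverse H\"older inequalities and weight dimensions. So far the matrix $A_\infty$ condition has served mainly to build function spaces. Here we ask what it yields for differential operators, and we test it on the square root problem.

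That problem, which originates in \cite{k}, asks whether the domain of the square root of a divergence form operator with complex coefficients is the domain of its form. McIntosh \cite{m72} showed that this is false for abstract forms. For uniformly elliptic operators it was proved by Coifman, McIntosh and Meyer \cite{cmm} when $n=1$ and by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{ahlmt} in general; see \cite{ahmt} for systems and \cite{beh} for rough domains. Cruz-Uribe and Rios \cite{cr} allowed a degeneracy given by a scalar $A_2$ weight, and Auscher, Ros\'en and Rule \cite{arr} treated systems with such a weight. Towards matrix weights, Ros\'en \cite{ro} proved a local $Tb$ theorem for matrix weighted paraproducts, and Brocchi and Ros\'en \cite{br} obtained the estimate for a class of anisotropic weights associated with suitable Riemannian metrics.

These works leave three natural questions. Can $A_2$ be relaxed to $A_\infty$? Can the weight be a matrix acting on the components of the solution? Can it be a matrix $A_2$ weight acting on the directions of the gradient? We answer all three.

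A \emph{matrix weight} is a measurable map $W$ from $\R^n$ to the positive definite $m\times m$ matrices with $\|W\|\in L^2_{\rm loc}$. Parts (i) and (ii) below are the case $p(\cdot)\equiv2$ of the classes in \cite{yyz}.

\begin{definition}
Let $W$ be a matrix weight.
\begin{itemize}
\item[(i)] $W\in\mathscr A_{2,\infty}$ means that
$$[W]_{\mathscr A_{2,\infty}}:=\sup_Q\exp\left(\fint_Q\log\left[\fint_Q\|W(x)W^{-1}(y)\|^2\,dx\right]^{1/2}dy\right)<\infty.$$
\item[(ii)] $W\in\mathscr A_2$ means that $[W]_{\mathscr A_2}^2:=\sup_Q\fint_Q\fint_Q\|W(x)W^{-1}(y)\|^2\,dx\,dy<\infty$.
\item[(iii)] $W$ \emph{supports a Poincar\'e inequality} if there are $s\in[1,2)$ and $\sigma,C_P\ge1$ such that, for all cubes $Q$ and all smooth $u:\R^n\to\C^m$,
\begin{equation}\label{poin}
\inf_{c\in\C^m}\left[\fint_Q|W(u-c)|^2\right]^{1/2}\le C_P\,\ell(Q)\left[\fint_{\sigma Q}|W\nabla u|^s\right]^{1/s}.
\end{equation}
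\end{itemize}
\end{definition}

When $m=1$, conditions (i) and (ii) say that $W^2\in A_\infty$ and $W^2\in A_2$. Let $L^2_W$ be the Hilbert space with norm $\|u\|_W:=\|Wu\|_{L^2}$, and let $H^1_W$ be the completion of $C_c^\infty(\R^n;\C^m)$ in the norm $(\|u\|_W^2+\|W\nabla u\|_{L^2}^2)^{1/2}$. Let $B$ be a bounded measurable function with values in the linear maps on $\C^{m\times n}$, and put
$$\fa(u,v):=\int_{\R^n}\langle BW\nabla u,W\nabla v\rangle\,dx.$$
We assume only G\aa rding's inequality: for some $\lambda_0>0$,
\begin{equation}\label{gard}
\re\fa(u,u)\ge\lambda_0\|W\nabla u\|_{L^2}^2,\qquad u\in C_c^\infty(\R^n;\C^m).
\end{equation}

\begin{theorem}\label{main}
Let $W\in\mathscr A_{2,\infty}$ support a Poincar\'e inequality, and let $B$ satisfy \eqref{gard}. Then $H^1_W\subset L^2_W$, and the maximal accretive operator $L=-W^{-2}\dv(WBW\nabla\,\cdot)$ defined by $\fa$ on $L^2_W$ satisfies
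$$D(L^{1/2})=H^1_W\qquad\text{and}\qquad\|WL^{1/2}u\|_{L^2}\sim\|W\nabla u\|_{L^2}.$$
The constants depend only on $n$, $m$, $[W]_{\mathscr A_{2,\infty}}$, $s$, $\sigma$, $C_P$, $\lambda_0$ and $\|B\|_\infty$.
\end{theorem}

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{main} holds in the following two cases:
\begin{itemize}
\item[{\rm(i)}] $W\in\mathscr A_2$;
\item[{\rm(ii)}] $W=w^{1/2}I_m$, where $w\in A_\infty$ and $\inf_c\int_Q|u-c|^2w\le C\ell(Q)^2\int_Q|\nabla u|^2w$ for all cubes $Q$ and all smooth $u$.
\end{itemize}
\end{corollary}

Case (ii) goes beyond \cite{cr} already for a single equation. For instance, when $n\ge2$ it includes $w=|x|^\gamma$ for every $\gamma>-n$ (see \cite{hkm}), whereas $A_2$ requires $\gamma<n$. Our second theorem shows that the Poincar\'e inequality cannot be dropped, and it answers the third question in the negative.

\begin{theorem}\label{counter}
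Let $\kappa\in(0,\frac12]$. In each of the following cases there is a measurable complex function $a$ with $|a-1|\le\kappa$ for which the form domain of $L$ is not contained in $D(L^{1/2})$.
\begin{itemize}
\item[{\rm(i)}] $n\ge3$ and $L=-w^{-1}\dv(aw\nabla\,\cdot)$ on $L^2(w\,dx)$, for some scalar weight $w\in\bigcap_{q>2}A_q$.
\item[{\rm(ii)}] $n\ge4$ and $L=-\dv(aW^2\nabla\,\cdot)$ on $L^2(\R^n)$, for some bounded, continuous, diagonal $n\times n$ matrix weight $W$ with $[W]_{\mathscr A_2}\le1+\kappa$.
\item[{\rm(iii)}] $n\ge3$ and $L=-\dv(a\nabla\,\cdot)$ on $L^2(\Omega)$ with form domain $H^1(\Omega)$, for some bounded open set $\Omega\subset\R^n$.
\end{itemize}
In {\rm(i)} and {\rm(ii)} the form domain is the closure of $C_c^\infty(\R^n)$ in the form norm.
\end{theorem}

To the best of our knowledge, both theorems and both cases of the corollary are new. We do not know what happens in Theorem \ref{counter} in the excluded low dimensions, nor whether $s=2$ is allowed in Theorem \ref{main} for general matrix weights.

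We comment on the proofs. The known weighted arguments replace $\nabla u$ by its Lebesgue averages. This is not possible for $\mathscr A_{2,\infty}$ weights, because $W^{-1}$ need not be locally integrable. Instead we measure the distance from $u$ to local solutions, and we take slopes from a Lipschitz extension of the weighted means of $u$. This reduces the problem to Dorronsoro's unweighted theorem \cite{d}. The resolvent test functions and the stopping argument over cones of directions are those of \cite{ahlmt}. Stopping times for reducing operators appear in \cite{v,ro}. In the counterexamples, the obstruction is the unboundedness of triangular truncation \cite{kp}, which McIntosh exploited for abstract forms \cite{m72,m82}. The task is to realize it with a scalar coefficient and a Muckenhoupt weight. We do so first on a finite graph and then imitate the graph by rooms joined through small windows, a device familiar from spectral geometry \cite{cdv}.

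The article is arranged as follows. Section \ref{s2} treats the positive results. Subsection \ref{s21} reduces Theorem \ref{main} to approximation by local solutions, Subsection \ref{s22} approximates Sobolev functions by affine ones, and Subsection \ref{s23} proves a Carleson estimate for affine functions. Subsection \ref{s24} combines these. Section \ref{s3} contains the counterexamples, with graphs in Subsection \ref{s31}, rooms in Subsection \ref{s32}, and the proof of Theorem \ref{counter} in Subsection \ref{s33}.

We close with notation. Cubes have sides parallel to the axes. A cube $Q$ has center $x_Q$ and side length $\ell(Q)$, and $\rho Q$ is its concentric dilate. The dyadic cubes form $\mathcal D$, and those contained in $Q$ form $\mathcal D(Q)$. For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Euclidean norm. We view $\nabla u$ as an $m\times n$ matrix and write $\xi x$ for the linear map with gradient $\xi$. We put $\|u\|_{W,E}:=\|Wu\|_{L^2(E)}$ and $M_sf:=[M(|f|^s)]^{1/s}$, where $M$ is the Hardy--Littlewood maximal operator. The symbols $\lesssim$ and $\sim$ hide constants that depend only on the fixed parameters.

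\section{The Square Root Estimate}\label{s2}

In this section $W$ and $B$ are as in Theorem \ref{main}. We begin with three preliminary facts. The first is McIntosh's quadratic estimate; see \cite{m86} and \cite[Chapters 6 and 7]{ha}.

\begin{lemma}\label{mc}
Let $L$ be a maximal accretive operator on a Hilbert space $H$. Put
$$R_t:=(I+t^2L)^{-1}\qquad\text{and}\qquad\Sq_L(u):=\int_0^\infty\|u-R_tu\|_H^2\,\frac{dt}{t^3}.$$
Then $u\in D(L^{1/2})$ if and only if $\Sq_L(u)<\infty$, and $\Sq_L(u)\sim\|L^{1/2}u\|_H^2$ with absolute constants.
\end{lemma}

We use the reducing operators $A_Q:=(\fint_QW^2)^{1/2}$. They satisfy $\|c\|_{W,Q}=|Q|^{1/2}|A_Qc|$ for constant $c$, and $\fint_Q\|WA_Q^{-1}\|^2\le m$. The next lemma is the only place where $\mathscr A_{2,\infty}$ is used. It rests on the distributional estimate for $A_QW^{-1}$ found in \cite[Section 3]{yyz}, whose short proof we include.

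\begin{lemma}\label{pack}
Let $Q$ be a cube and $\Lambda\ge4m$. Any family of disjoint cubes $I\subset Q$ with
\begin{equation}\label{far}
\max\{\|A_IA_Q^{-1}\|,\|A_QA_I^{-1}\|\}>\Lambda
\end{equation}
has total measure at most $C|Q|/\log\Lambda$.
\end{lemma}

\begin{proof}
If $\|A_IA_Q^{-1}\|>\Lambda$, then $\fint_I\|WA_Q^{-1}\|^2>\Lambda^2$. So these cubes have total measure at most $m\Lambda^{-2}|Q|$.

Since $\|A_QW^{-1}(y)\|^2\le\fint_Q\|W(x)W^{-1}(y)\|^2dx$, the mean of $\log\|A_QW^{-1}\|$ over $Q$ is at most $\log[W]_{\mathscr A_{2,\infty}}$. The negative part of this logarithm is at most $\log_+\|WA_Q^{-1}\|\le\|WA_Q^{-1}\|^2$. Hence
$$\fint_Q\log_+\|A_QW^{-1}\|\le m+\log[W]_{\mathscr A_{2,\infty}}.$$
On at least half of any cube $I$ we have $\|WA_I^{-1}\|^2\le2m$. If $\|A_QA_I^{-1}\|>\Lambda$, then $\|A_QW^{-1}\|>\Lambda/\sqrt{2m}$ on that half. Chebyshev's inequality completes the argument.
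\end{proof}

Applied to a single cube, the lemma gives the \emph{doubling property}: if $I\subset Q$ and $\ell(I)\sim\ell(Q)$, then $\|A_IA_Q^{-1}\|+\|A_QA_I^{-1}\|\lesssim1$. From now on we fix $\Lambda$ so that the bound in Lemma \ref{pack} is at most $|Q|/4$, and we call $I$ \emph{far from} $Q$ if \eqref{far} holds.

For $u$ locally in $L^2_W$, define
$$u_Q:=A_Q^{-2}\fint_QW^2u\qquad\text{and}\qquad\omega_Q(u):=\frac{1}{\ell(Q)|Q|^{1/2}}\inf_{c\in\C^m}\|u-c\|_{W,3Q}.$$
Since $u_Q$ is the orthogonal projection of $u$ onto the constants on $Q$, we have $|A_Q(u_Q-c)|\le|Q|^{-1/2}\|u-c\|_{W,Q}$ for every $c$. By doubling, if $Q'\subset3Q$ and $\ell(Q')\ge\ell(Q)/2$, then
\begin{equation}\label{means}
|A_Q(u_{Q'}-u_Q)|+|Q|^{-1/2}\|u-u_Q\|_{W,3Q}\lesssim\ell(Q)\,\omega_Q(u).
\end{equation}
By \eqref{poin} and density, every $u\in H^1_W$ satisfies
\begin{equation}\label{osc}
\omega_Q(u)\lesssim\mu_Q(u):=\left[\fint_{3\sigma Q}|W\nabla u|^s\right]^{1/s}\le\inf_QM_s(W\nabla u).
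\end{equation}

The third fact adapts an argument of Franchi, Haj\l asz and Koskela \cite{fhk}.

\begin{lemma}\label{closable}
The natural map $H^1_W\to L^2_W$ is injective.
\end{lemma}

\begin{proof}
Let $u_i\in C_c^\infty$ satisfy $u_i\to0$ in $L^2_W$ and $W\nabla u_i\to F$ in $L^2$. By \eqref{osc},
$$\omega_Q(u_i)=\lim_{j\to\infty}\omega_Q(u_i-u_j)\lesssim\left[\fint_{3\sigma Q}|W\nabla u_i-F|^2\right]^{1/2}.$$
As $Q$ shrinks to a Lebesgue point $x$ of $W^2$, the left side tends to $c_n|W(x)\nabla u_i(x)|$ with $c_n>0$. Thus $|W\nabla u_i|\lesssim|W\nabla u_i-F|$ almost everywhere, and letting $i\to\infty$ gives $F=0$.
\end{proof}

So $\fa$ is a closed, densely defined sectorial form, and $L$ is well defined.

\subsection{Approximation by Local Solutions}\label{s21}

Call $(b,f)\in H^1_W\times L^2_W$ a \emph{solution pair for $Q$} if $\fa(b,v)=\langle f,v\rangle_W$ for all smooth $v$ with compact support in the interior of $3Q$. Define
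$$\beta_Q(u)^2:=\inf\left\{\ell(Q)^{-2}\|u-b\|_{W,3Q}^2+\ell(Q)^2\|f\|_{W,3Q}^2\right\},$$
where $(b,f)$ runs over all such pairs. Being a distance to a subspace of a Hilbert space, $\beta_Q$ is a Hilbertian seminorm. It depends only on $u|_{3Q}$ and vanishes on constants. Therefore
\begin{equation}\label{triv}
\beta_Q(u)\le\ell(Q)^{-1}\inf_c\|u-c\|_{W,3Q}=|Q|^{1/2}\omega_Q(u).
\end{equation}

\begin{proposition}\label{reduce}
For every $u\in L^2_W$, we have $\Sq_L(u)\lesssim\sum_{Q\in\mathcal D}\beta_Q(u)^2$.
\end{proposition}

\begin{proof}
Let $t\le\ell:=\ell(Q)$, let $(b,f)$ be a solution pair for $Q$, and put $z:=R_tu-b$. Take a smooth $\eta$ with compact support in the interior of $3Q$ such that $0\le\eta\le1$, $\eta=1$ on $Q$ and $|\nabla\eta|\lesssim1/\ell$. Then
$$\|\eta z\|_W^2+t^2\fa(z,\eta^2z)=\langle u-b-t^2f,\eta^2z\rangle_W.$$
With $X:=W\nabla(\eta z)$ and $Y:=Wz\otimes\nabla\eta$, we have $\fa(z,\eta^2z)=\int\langle B(X-Y),X+Y\rangle$. By \eqref{gard} and Young's inequality, its real part is at least $-C\|Y\|_{L^2}^2$. Hence
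$$\|z\|_{W,Q}\le\|u-b-t^2f\|_{W,3Q}+C(t/\ell)\|z\|_{W,3Q}.$$
Since $u-R_tu=(u-b)-z$, taking the infimum over $(b,f)$ yields
$$\|u-R_tu\|_{W,Q}\le C\ell\beta_Q(u)+C(t/\ell)\|u-R_tu\|_{W,3Q}.$$
Square this and sum over the dyadic cubes of side $\ell$. If $t\le\varepsilon_0\ell$ with $\varepsilon_0$ small, the last term is absorbed, and so $\|u-R_tu\|_W^2\lesssim\ell^2\sum_{\ell(Q)=\ell}\beta_Q(u)^2$. It remains to integrate over $\varepsilon_0\ell/2<t\le\varepsilon_0\ell$ and to sum over $\ell\in2^{\mathbb Z}$.
\end{proof}

\subsection{Affine Approximation on Trees}\label{s22}

A \emph{tree with top} $P\in\mathcal D$ is a family $\T\subset\mathcal D(P)$ that contains $P$ and contains the parent of each of its other members.

\begin{proposition}\label{tree}
Let $\T$ be a tree with top $P$, let $A$ be a positive definite matrix, and let $u$ be locally in $L^2_W$. Suppose that
$$\|A_QA^{-1}\|\le\Lambda,\qquad\|AA_Q^{-1}\|\le\Lambda,\qquad\omega_Q(u)\le\lambda\qquad\text{for all }Q\in\T.$$
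Then there is a Lipschitz map $g:\R^n\to\C^m$ such that
$$|A\nabla g|\le C_1\lambda,\qquad\sup|Ag|\le\sup_{Q\in\T}|Au_Q|,\qquad\sum_{Q\in\T}\beta_Q(u-\xi_Qx)^2\lesssim\lambda^2|P|,$$
where $\xi_Q:=\fint_Q\nabla g$ and $C_1$ depends only on the fixed parameters.
\end{proposition}

The proof needs the following form of Dorronsoro's theorem \cite{d}, in which the slopes are prescribed.

\begin{lemma}\label{dor}
Put $\rho_Q(g):=\ell(Q)^{-1}\inf_c\|g-c-(\fint_Q\nabla g)x\|_{L^2(3Q)}$. For Lipschitz $g$ and $P\in\mathcal D$,
$$\sum_{Q\in\mathcal D(P)}\rho_Q(g)^2\lesssim\|\nabla g\|_\infty^2|P|.$$
\end{lemma}

\begin{proof}
After subtracting a constant and cutting off outside $3P$, it suffices to show that $\sum_{\mathcal D}\rho_Q(g)^2\lesssim\|\nabla g\|_{L^2}^2$ for $g\in H^1(\R^n)$. Let $\ell=\ell(Q)$, and take norms in $L^2(3Q)$. Poincar\'e's inequality, used twice, gives $\rho_Q(g)\lesssim\ell\|\nabla^2g\|$. The divergence theorem and the trace inequality give $\rho_Q(g)^2\lesssim\ell^{-2}\|g\|^2+\ell^{-1}\|g\|\,\|\nabla g\|$. Hence the Littlewood--Paley piece $g_j$ of frequency $2^j$ satisfies
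$$\sum_{\ell(Q)=2^{-k}}\rho_Q(g_j)^2\lesssim2^{-|j-k|}\|\nabla g_j\|_{L^2}^2.$$
As $\rho_Q$ is a seminorm, Young's inequality for sequences gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
Let $Q\ne Q'$ be in $\T$, and put $r:=\ell(Q)+\ell(Q')+|x_Q-x_{Q'}|$. These cubes have ancestors in $\T$ of a common side $\lesssim r$ that are equal or adjacent. Summing \eqref{means} along the two chains gives $|A(u_Q-u_{Q'})|\lesssim\lambda r$. The distance between $(x_Q,\ell(Q))$ and $(x_{Q'},\ell(Q'))$ in $\R^{n+1}$ is comparable to $r$. So $(x_Q,\ell(Q))\mapsto Au_Q$ is $C\lambda$-Lipschitz. By Kirszbraun's theorem it extends to a $C\lambda$-Lipschitz map $G$ on $\R^{n+1}$. Composing with the projection onto a ball, we may assume that $|G|\le\sup_\T|Au_Q|$. Put $g:=A^{-1}G(\cdot,0)$. The first two assertions hold, and
\begin{equation}\label{close}
|A(g-u_Q)|\lesssim\lambda\ell(Q)\quad\text{on }Q,\qquad Q\in\T.
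\end{equation}

Let $\mathcal I$ be the family of maximal cubes in $\mathcal D(P)\setminus\T$, and let $E:=P\setminus\bigcup\mathcal I$. By Lebesgue differentiation, $u=g$ and $\|WA^{-1}\|\le\Lambda$ almost everywhere on $E$.

Let $I\in\mathcal I$, with parent $\widehat I\in\T$, and let $\alpha$ be an affine map with $|A\nabla\alpha|\le C_1\lambda$. By \eqref{means}, $\|u-u_{\widehat I}\|_{W,I}\lesssim\lambda\ell(I)|I|^{1/2}$. By \eqref{close},
$$\sup_I|A(u_{\widehat I}-\alpha)|\lesssim\lambda\ell(I)+\inf_I|A(g-\alpha)|.$$
Also $\int_I\|WA^{-1}\|^2\le m\Lambda^2|\widehat I|$. Altogether,
\begin{equation}\label{stopped}
\|u-\alpha\|_{W,I}^2\lesssim\lambda^2\ell(I)^2|I|+\|A(g-\alpha)\|_{L^2(I)}^2.
\end{equation}

Call $Q\in\T$ \emph{inner} if all $3^n$ dyadic cubes of side $\ell(Q)$ in $3Q$ belong to $\T$. In that case $3Q$ is the union of $E\cap3Q$ and of members of $\mathcal I$. Using \eqref{triv} and \eqref{stopped} with $\alpha=c+\xi_Qx$, and optimizing in $c$, we get
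$$\beta_Q(u-\xi_Qx)^2\lesssim\rho_Q(Ag)^2+\lambda^2\sum_{I\in\mathcal I,\ I\subset3Q}\frac{\ell(I)^2}{\ell(Q)^2}|I|.$$
By Lemma \ref{dor} and a geometric series, the sum over the inner cubes is $\lesssim\lambda^2|P|$.

Every other $Q\in\T$ touches the boundary of some $I\in\mathcal I\cup\{P\}$ with $\ell(I)\ge\ell(Q)$. For fixed $I$, the measures of such cubes add up to at most $C|I|$. For each of them, \eqref{triv} and doubling give $\beta_Q(u-\xi_Qx)^2\lesssim\lambda^2|Q|$. So they also contribute $\lesssim\lambda^2|P|$.
\end{proof}

\subsection{A Carleson Estimate for Linear Functions}\label{s23}

Put $\Gamma_Q:=\sup\{\beta_Q(\xi x)^2:\ \xi\in\C^{m\times n},\ |A_Q\xi|\le1\}$.

\begin{proposition}\label{carl}
For every $Q_0\in\mathcal D$, we have $\sum_{Q\in\mathcal D(Q_0)}\Gamma_Q\lesssim|Q_0|$.
\end{proposition}

\begin{proof}
For $F\in\mathcal D$, let $\T_F$ be the tree of cubes in $\mathcal D(F)$ that lie in no dyadic subcube of $F$ far from $F$. By the choice of $\Lambda$, the family $\mathcal D(Q_0)$ splits into such trees with $\sum|F|\le\frac43|Q_0|$. So it suffices to prove $\sum_{\T_F}\Gamma_Q\lesssim|F|$.

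Fix $F$ and put $A:=A_F$. For $Q\in\T_F$, let $\nu_Q$ be a unit vector in $\C^{m\times n}$ that maximizes the Hilbertian seminorm $\zeta\mapsto\beta_Q(A^{-1}\zeta x)$. By the spectral theorem,
\begin{equation}\label{top}
\Gamma_Q|\langle\zeta,\nu_Q\rangle|^2\le\Lambda^2\beta_Q(A^{-1}\zeta x)^2,\qquad\zeta\in\C^{m\times n}.
\end{equation}
We shall find $\delta,\theta\in(0,1)$, depending only on the fixed parameters, with the following property. For each unit vector $\nu$ and each $P\in\T_F$, there are disjoint cubes $J\in\mathcal D(P)$ such that
\begin{equation}\label{claim}
\sum|J|\le(1-\theta)|P|\qquad\text{and}\qquad{\sum}'\,\Gamma_Q\lesssim|P|.
\end{equation}
Here $\sum'$ runs over the $Q\in\T_F\cap\mathcal D(P)$ that lie in no $J$ and satisfy $|\nu_Q-\nu|\le\delta$. Given this, start from $P=F$ and iterate on those $J$ that belong to $\T_F$. The cubes of $\T_F$ with $|\nu_Q-\nu|\le\delta$ then contribute $\lesssim|F|/\theta$, and a finite $\delta$-net of directions $\nu$ gives the proposition.

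\emph{The test function.} Let $\ell:=\ell(P)$ and $\tau:=\varepsilon\ell$, with $\varepsilon\in(0,1)$ chosen below. Let $h$ be the product of $A^{-1}\nu(x-x_P)$ and a standard cutoff that equals $1$ on $3P$ and vanishes outside $4P$. By doubling, $\|W\nabla h\|_{L^2}^2\lesssim|P|$. Put $f:=R_\tau h$ and $v:=f-h=-\tau^2Lf$. Then $\|v\|_W^2+\tau^2\fa(v,v)=-\tau^2\fa(h,v)$, and hence, uniformly in $\varepsilon$,
\begin{equation}\label{test}
\|W\nabla v\|_{L^2}^2\lesssim|P|,\qquad\|v\|_W^2\lesssim\tau^2|P|.
\end{equation}
Since $(f,Lf)$ is a solution pair for every cube,
\begin{equation}\label{good}
\sum_{Q\in\mathcal D(P)}\beta_Q(f)^2\lesssim\ell^2\|Lf\|_W^2\lesssim\varepsilon^{-2}|P|.
\end{equation}

\emph{The first stopping rule.} By \eqref{osc}, \eqref{test} and the $L^2$ bound for $M_s$, the maximal cubes $J\in\mathcal D(P)$ with $\omega_J(v)>\lambda$ cover at most $C_2\lambda^{-2}|P|$. Fix $\lambda$ so large that
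$$C_2\lambda^{-2}\le\theta:=(8C_1\lambda+4)^{-1}.$$
The cubes of $\T_F\cap\mathcal D(P)$ that lie in no such $J$ form a tree $\T$ with top $P$. Let $g$ and $\xi_Q$ be given by Proposition \ref{tree} for $v$ and $\T$.

Let $\rho\in(0,1)$ be a power of $2$. If $Q\in\T$ and $\ell(Q)\ge\rho\ell$, then \eqref{test} gives $|Av_Q|\lesssim\varepsilon\rho^{-n/2}\ell$. A smaller $Q\in\T$ can be compared with its ancestor of side $\rho\ell$ by \eqref{means}. Thus $\sup|Ag|\lesssim(\varepsilon\rho^{-n/2}+\lambda\rho)\ell$. Choose first $\rho$ and then $\varepsilon$ so small that the divergence theorem gives $|A\xi_P|\le\frac14$.

\emph{The second stopping rule.} Let $\varphi:=\re\langle A\nabla g,\nu\rangle$, so that $|\varphi|\le C_1\lambda$. Suppose that the maximal cubes $J\in\mathcal D(P)$ with $\fint_J\varphi<-\frac12$ cover a fraction $b$ of $P$. Then
$$-\frac14\le\fint_P\varphi\le-\frac b2+(1-b)C_1\lambda,$$
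which gives $b\le1-2\theta$. Hence the maximal cubes among those produced by the two rules satisfy the first inequality in \eqref{claim}.

Take $\delta:=(4+4C_1\lambda)^{-1}$, and let $Q$ occur in $\sum'$. Then $Q\in\T$, and $\zeta_Q:=\nu+A\xi_Q$ satisfies $\re\langle\zeta_Q,\nu\rangle\ge\frac12$ and $|\zeta_Q|\le1+C_1\lambda$. So $|\langle\zeta_Q,\nu_Q\rangle|\ge\frac14$. On $3Q$, the function $A^{-1}\zeta_Qx$ differs from $f-(v-\xi_Qx)$ by a constant. By \eqref{top},
$$\Gamma_Q\lesssim\beta_Q(f)^2+\beta_Q(v-\xi_Qx)^2.$$
Now \eqref{good} and Proposition \ref{tree} give the second inequality in \eqref{claim}.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{s24}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in H^1_W$. The \emph{stopping children} of $F\in\mathcal D$ are the maximal $I\in\mathcal D(F)$ that are far from $F$ or satisfy $\mu_I(u)>C_0\mu_F(u)$. By Lemma \ref{pack} and the weak type $(1,1)$ of $M$, we can fix $C_0$ so that they cover at most half of $F$. Start with all dyadic cubes of side $2^k$ and iterate. The dyadic cubes of side at most $2^k$ then split into trees $\T(F)$, and the parts $E_F$ of the tops not covered by stopping children are disjoint, with $|E_F|\ge|F|/2$.

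By \eqref{osc}, Proposition \ref{tree} applies to $\T(F)$ with $A=A_F$ and $\lambda=C\mu_F(u)$. Together with Proposition \ref{carl}, it gives
$$\sum_{Q\in\T(F)}\beta_Q(u)^2\le2\sum_{Q\in\T(F)}\left[\beta_Q(u-\xi_Qx)^2+\Gamma_Q|A_Q\xi_Q|^2\right]\lesssim\mu_F(u)^2|F|\lesssim\int_{E_F}[M_s(W\nabla u)]^2.$$
Sum over $F$, use $s<2$, and let $k\to\infty$. By Proposition \ref{reduce} and Lemma \ref{mc}, we obtain $u\in D(L^{1/2})$ and $\|L^{1/2}u\|_W\lesssim\|W\nabla u\|_{L^2}$.

The same holds for $L^*$, which corresponds to $B^*$. Hence, for $u\in D(L)$,
$$\lambda_0\|W\nabla u\|_{L^2}^2\le|\langle L^{1/2}u,(L^*)^{1/2}u\rangle_W|\lesssim\|L^{1/2}u\|_W\|W\nabla u\|_{L^2}.$$
Since $D(L)$ is a core for $L^{1/2}$, this gives $D(L^{1/2})\subset H^1_W$ and the reverse estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Jensen's inequality gives $W\in\mathscr A_{2,\infty}$. Inequality \eqref{poin} is due to Isralowitz and Moen \cite{im}; here is a short proof. By \cite{g}, $\sup_I\fint_I\|A_IW^{-1}\|^{s'}<\infty$ for all $s<2$ close to $2$. Hence $\fint_I|A_I\nabla u|\lesssim(\fint_I|W\nabla u|^s)^{1/s}$. Let $d_k$ be the $k$th unweighted dyadic martingale difference of $u$ on $Q$, and let $I$ run over the $k$th generation. By doubling and the unweighted $L^1$ Poincar\'e inequality,
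$$\|d_k\|_{W,Q}^2\lesssim\sum_I|I|\ell(I)^2\left[\fint_I|W\nabla u|^s\right]^{2/s}\le2^{kn(2/s-1)-2k}\ell(Q)^2|Q|\left[\fint_Q|W\nabla u|^s\right]^{2/s}.$$
If $n(2/s-1)<2$, we can sum the square roots over $k$, and \eqref{poin} follows.

(ii) Write $\langle w\rangle_Q:=\fint_Qw$. A doubling weight that supports the stated inequality supports a weighted $(1,q)$-Poincar\'e inequality for some $q<2$ \cite{kz}. For $q$ close to $2$, it then supports the $(2,q)$-inequality \cite{hk}:
$$\inf_c\left[\langle w\rangle_Q^{-1}\fint_Q|u-c|^2w\right]^{1/2}\lesssim\ell(Q)\left[\langle w\rangle_{\sigma Q}^{-1}\fint_{\sigma Q}|\nabla u|^qw\right]^{1/q}.$$
Let $q<s<2$ and $r:=(1-q/2)s/(s-q)$. Since $r\to1$ as $s\to2$, we can choose $s$ so that $w$ satisfies the reverse H\"older inequality with exponent $r$. With means over $\sigma Q$, H\"older's inequality gives
$$\fint|\nabla u|^qw\le\left[\fint|w^{1/2}\nabla u|^s\right]^{q/s}\left[\fint w^r\right]^{1-q/s}\lesssim\left[\fint|w^{1/2}\nabla u|^s\right]^{q/s}\langle w\rangle_{\sigma Q}^{1-q/2}.$$
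These two displays imply \eqref{poin}.
\end{proof}

\section{Counterexamples}\label{s3}

Fix $\kappa\in(0,\frac12]$. Each example below consists of a Hilbert space $H$, an energy $\E$, and a form $\fa$ obtained by inserting into $\E$ a scalar coefficient $a$ with $|a-1|\le\kappa$. We write $L$ for the operator of $\fa$. The ratio $\Sq_L(u)/\E(u)$ does not change if the inner product, or both forms, are multiplied by a positive constant. Consequently it is also invariant under translations and dilations.

\subsection{Finite Graphs}\label{s31}

For a finite simple graph with vertex set $X$, masses $\varrho:X\to(0,\infty)$ and coefficients $a_e$ on the edges, put
$$\|f\|_H^2:=\sum_{x\in X}\varrho(x)|f(x)|^2,\qquad\E(f):=\sum_e|\nabla_ef|^2,\qquad\fa(f,g):=\sum_ea_e\nabla_ef\,\overline{\nabla_eg}.$$
Here $\nabla_ef$ is the increment of $f$ along $e$, in a fixed orientation.

\begin{proposition}\label{graph}
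Let $K>0$ and $c_0\in(0,1]$. There is a finite simple graph such that, for all masses $\varrho:X\to[c_0,1]$, there are coefficients with $|a_e-1|\le\kappa$ and a function $f$ with $\Sq_L(f)>K\E(f)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the graph.} Let $N$ be large, and consider the real symmetric $N\times N$ matrix with entries $\frac1{2\pi}\int_{-\pi/2}^{\pi/2}e^{i(j-k)t}dt$. Its norm is at most $1$. Testing on the unit vector $(N^{-1/2}i^j)_j$ shows that its strictly upper triangular part has norm at least
$$\sum_{l<N,\ l\text{ odd}}\frac{1-l/N}{\pi l}\gtrsim\log N.$$
Rational orthogonal matrices are dense in the orthogonal group. So, after diagonalizing and perturbing, we find a rational orthonormal basis $o_1,\dots,o_N$ and numbers $b_i\in[-1,1]$ such that the strictly upper triangular part of $\mathsf M:=\sum_ib_io_io_i^{\mathsf T}$ has norm at least $c\log N$, with $c$ absolute. Choose an integer $q\ge2$ with all $qo_i\in\mathbb Z^N$, and let $\Theta:=\{qo_1,\dots,qo_N,e_1,\dots,e_N\}$. Then
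\begin{equation}\label{frame}
\sum_{\vartheta\in\Theta}\vartheta_j\vartheta_k=(q^2+1)\delta_{jk}.
\end{equation}
For a large integer $T$, put $n_j:=T^{2(N+1-j)}$ and $X:=\prod_{j=1}^N\{1,\dots,n_j\}$. Join $x$ to $x+\vartheta$ whenever both lie in $X$ and $\vartheta\in\Theta$. The graph is connected.

Divide the inner product and all forms by $|X|$. Let $\fb$ be the form with coefficient $b_i$ on the edges of direction $qo_i$ and coefficient $0$ on the others. The coordinate functions $\phi_j(x):=x_j$ satisfy
\begin{equation}\label{coord}
\|\phi_j\|_H\le n_j,\qquad\E\Big(\sum_jy_j\phi_j\Big)\le2q^2|y|^2,\qquad\lim_{T\to\infty}\fb(\phi_j,\phi_k)=q^2\mathsf M_{jk}.
\end{equation}

\emph{Step 2: each $\phi_k$ is almost harmonic at the next scale.} We claim that, for $k<N$ and all $g$,
\begin{equation}\label{harm}
|\E(g,\phi_k)|\le\delta\left[\E(g)^{1/2}+\|g\|_H/n_{k+1}\right],\qquad\delta:=C(N,q,c_0)T^{-1/2}.
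\end{equation}
Let $\partial_jg(y):=g(y+e_j)-g(y)$. Write each increment $g(x+\vartheta)-g(x)$ as a sum of coordinate increments along a fixed monotone lattice path, which stays in $X$. The condition $x+\vartheta\in X$ excludes only a fraction $O(1/n_N)$ of the points. By the Cauchy--Schwarz inequality,
$$\frac1{|X|}\sum_x[g(x+\vartheta)-g(x)]=\sum_j\frac{\vartheta_j}{|X|}\sum_y\partial_jg(y)+O(n_N^{-1/2})\E(g)^{1/2}.$$
Multiply by $\vartheta_k$, sum over $\Theta$, and use \eqref{frame}. This gives
$$\E(g,\phi_k)=\frac{q^2+1}{|X|}\sum_y\partial_kg(y)+O(T^{-1})\E(g)^{1/2}.$$
In the last sum write $1=\psi+(1-\psi)$, where $\psi(y):=\min\{1,T\dist(y_k,\{1,n_k\})/n_k\}$. The function $1-\psi$ is supported on a fraction $O(1/T)$ of $X$, so it contributes $O(T^{-1/2})\E(g)^{1/2}$. After summation by parts, $\psi$ contributes $O(T/n_k)\|g\|_H=O(T^{-1})\|g\|_H/n_{k+1}$. This proves \eqref{harm}.

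Let $L_z$ be the operator of $\E+z\fb$. Put $\phi_k':=(I+n_{k+1}^2L_0)^{-1}\phi_k$ and $g:=\phi_k-\phi_k'=n_{k+1}^2L_0\phi_k'$. Then $\E(g,\phi_k)=\E(g)+\|g\|_H^2/n_{k+1}^2$, so \eqref{harm} yields
\begin{equation}\label{split}
\E(\phi_k-\phi_k')^{1/2}\le2\delta,\qquad\|L_0\phi_k'\|_H\le2\delta/n_{k+1}.
\end{equation}

\emph{Step 3: differentiating the square root.} For $|z|<1$, the operator $L_z$ vanishes on constants and is strictly accretive on their orthogonal complement. So $L_z^{1/2}$ is holomorphic in $z$. Suppose that $\|L_z^{1/2}f\|_H\le\kappa K_1\E(f)^{1/2}$ for all $f$ and all $|z|\le\kappa$. The derivative $Y$ of $L_z^{1/2}$ at $z=0$ is self-adjoint, and Cauchy's estimate gives $\|Yf\|_H\le K_1\|L_0^{1/2}f\|_H$. Put $\fy(f,g):=\langle Yf,L_0^{1/2}g\rangle_H=\langle f,YL_0^{1/2}g\rangle_H$. Then
$$|\fy(f,g)|\le K_1\E(f)^{1/2}\E(g)^{1/2},\qquad|\fy(f,g)|\le K_1\|f\|_H\|L_0g\|_H.$$
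Differentiating $(L_z^{1/2})^2=L_z$ gives $\fb(f,g)=\fy(f,g)+\overline{\fy(g,f)}$.

By \eqref{coord}, the matrix $(\fy(\phi_j,\phi_k))_{j,k}$ has norm at most $2q^2K_1$, and so does its diagonal. If $j>k$, the two bounds for $\fy$, together with \eqref{coord} and \eqref{split}, give $|\fy(\phi_j,\phi_k)|\le6q\delta K_1$. If $j<k$, it follows that $|\fy(\phi_j,\phi_k)-\fb(\phi_j,\phi_k)|\le6q\delta K_1$. Therefore the strictly upper triangular part of $(\fb(\phi_j,\phi_k))_{j,k}$ has norm at most $(4q^2+6qN\delta)K_1$.

Take $T$ large in terms of $N$, $q$, $c_0$ and $\mathsf M$. By \eqref{coord} we conclude that $K_1\ge\frac c{10}\log N$. For $N$ large, Lemma \ref{mc} now gives the proposition, with $\fa=\E+z\fb$ for some $|z|\le\kappa$.
\end{proof}

\subsection{Rooms and Windows}\label{s32}

Let $\mathbb G$ be the set of points of $\R^n$ with at least one integer coordinate.

\begin{proposition}\label{rooms}
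Let $n\ge3$, $K>0$ and $(\alpha,\gamma)\in\{(1,1),(0,1),(0,0)\}$. There exist an open box $\Pi$, a closed set $Z$ with $\partial\Pi\subset Z\subset\overline\Pi\cap\mathbb G$, and a function $a$ with $|a-1|\le\kappa$, such that $d:=\dist(\cdot,Z)\le1$ on $\Pi$ and the following holds. Put $\Omega:=\Pi\setminus Z$ and
$$H:=L^2(\Omega,d^\alpha dx),\qquad\E(u):=\int_\Omega|\nabla u|^2d^\gamma,\qquad\V:=\{u\in H\cap H^1_{\rm loc}(\Omega):\E(u)<\infty\}.$$
Then the operator of $\fa(u,v):=\int_\Omega a\nabla u\cdot\overline{\nabla v}\,d^\gamma$ on $\V$ satisfies $\Sq_L(u)>K\E(u)>0$ for some $u\in\V$.
\end{proposition}

We first study a single window. Let $Z_*:=\{y:y_3=0,\ |y|\ge1\}$, $d_*:=\dist(\cdot,Z_*)$ and $\E_*(h):=\int|\nabla h|^2d_*^\gamma$ for $h\in H^1_{\rm loc}(\R^n\setminus Z_*)$.

\begin{lemma}\label{window}
For every $\delta>0$ there is $\chi\in H^1_{\rm loc}(\R^n\setminus Z_*)$, with values in $[0,1]$ and equal to $\mathbf 1_{\{y_3>0\}}$ outside a bounded set, such that $0<\E_*(\chi)<\infty$ and
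$$|\E_*(\chi,h)|\le\delta\,\E_*(\chi)^{1/2}\E_*(h)^{1/2}$$
for all $h$ of finite energy and bounded support.
\end{lemma}

\begin{proof}
Let $c_*<\infty$ be the infimum of $\E_*(\chi)$ over all $\chi$ equal to $\mathbf 1_{\{y_3>0\}}$ outside a bounded set. We show that $c_*>0$. Let $y'$ collect the coordinates other than $y_3$. On $\Sigma:=\{|y'|<(1+|y_3|)/2\}$ we have $d_*\gtrsim1+|y_3|$. Every competitor passes from $0$ to $1$ along almost every curve $y'=(1+|y_3|)p$ with $|p|<\frac12$. Integrating in $p$ gives
$$1\lesssim\int_\Sigma|\nabla\chi|(1+|y_3|)^{1-n}dy\lesssim\E_*(\chi)^{1/2}\left[\int_\R(1+|t|)^{1-n-\gamma}dt\right]^{1/2},$$
and the last integral is finite because $n\ge3$.

Choose a competitor with $\E_*(\chi)\le(1+\delta^2)c_*$. By truncation we may assume that $0\le\chi\le1$. Minimizing $\E_*(\chi+zh)\ge c_*$ over $z\in\C$ gives the stated inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rooms}]
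\emph{Step 1: the geometry.} Take the graph of Proposition \ref{graph} with $c_0:=\int_{[0,1]^n}\dist(x,\mathbb G)\,dx$, and label its vertices $1,\dots,\nu$. The \emph{room} $U_v$ is the interior of
$$\Big(\big([0,\nu]\times[v-1,v]\times[-1,0]\big)\cup\big([v-1,v]\times[0,\nu]\times[0,1]\big)\Big)\times[0,1]^{n-3}.$$
Each room consists of two crossed bars and has volume $2\nu$. The rooms tile a box $\Pi$. For an edge $e=\{v,v'\}$ with $v<v'$, let $x_e:=(v'-\frac12,v-\frac12,0,\frac12,\dots,\frac12)$. This is the center of a unit face with $U_v$ below it and $U_{v'}$ above it. For $0\le r<\frac1{16}$, put
$$Z_r:=\bigcup_v\partial U_v\setminus\bigcup_eB(x_e,r),\qquad d_r:=\dist(\cdot,Z_r).$$
On $\Pi$ we have $d_0\le d_r\le\min\{1,d_0+r\}$. For $r>0$, we have $d_r(x)=rd_*((x-x_e)/r)$ on $B_e:=B(x_e,\frac18)$.

The masses $\varrho(v):=\int_{U_v}d_0^\alpha$ satisfy $c_0\le\varrho(v)/(2\nu)\le1$. So Proposition \ref{graph} provides coefficients $a_e$ and a function $f$ for these masses. We mark objects on the graph by the index $G$. Let $a:=a_e$ on $B_e$ and $a:=1$ elsewhere.

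Let $\delta\le\frac12$, take $\chi$ from Lemma \ref{window}, and let $r$ be so small that $\chi(y/r)=\mathbf 1_{\{y_3>0\}}$ for $|y|\ge\delta/16$. We work with $Z=Z_r$. Put $\chi_e:=\chi((\cdot-x_e)/r)$ and $c:=r^{n-2+\gamma}\E_*(\chi)$, which is the energy of $\chi_e$ on $B_e$. For a function $\varphi$ on the graph, let $J\varphi$ equal $\varphi(v)+\chi_e\nabla_e\varphi$ on $B_e$, where $\nabla_e\varphi=\varphi(v')-\varphi(v)$, and equal $\varphi(v)$ on the rest of $U_v$. Then $\E(J\varphi)=c\,\E_G(\varphi)$. For $g\in\V$, put $g^\flat(v):=\varrho(v)^{-1}\int_{U_v}g\,d_0^\alpha$.

In the rest of the proof, constants may depend on the graph but not on $\delta$ or $r$. The term $o(1)$ refers to $\delta\to0$, which forces $r\to0$.

\emph{Step 2: consistency.} We claim that, for fixed $\varphi$ and all $g\in\V$,
\begin{align}
|\langle J\varphi,g\rangle_H-\langle\varphi,g^\flat\rangle_G|&\le o(1)\|g\|_H,\label{c1}\\
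|c^{-1}\fa(J\varphi,g)-\fa_G(\varphi,g^\flat)|&\le o(1)[c^{-1}\E(g)]^{1/2}.\label{c2}
\end{align}
Estimate \eqref{c1} holds because $J\varphi$ is bounded and equals $\varphi(v)$ on $U_v$ outside a set of measure $o(1)$, and because $(d_r^\alpha-d_0^\alpha)^2/d_r^\alpha\le r$.

Each room is a bounded John domain. The improved Poincar\'e inequality \cite{hs} states that $\inf_{z\in\C}\int_U|g-z|^2\lesssim\int_U|\nabla g|^2\dist(\cdot,\partial U)^2$ on such a domain $U$. Since $d_0^2\le d_r^\gamma$, it gives
\begin{equation}\label{room}
\int_{U_v}|g-g^\flat(v)|^2dx\lesssim\E(g).
\end{equation}
Fix $e$, and let $\eta\in C_c^\infty(B_e)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $B(x_e,\frac1{16})$. Put $h:=\eta(g-Jg^\flat)$. On the support of $\nabla\eta$, the function $Jg^\flat$ equals $g^\flat(v)$ in $U_v$ and $g^\flat(v')$ in $U_{v'}$. So \eqref{room} gives
$$\E(h)^{1/2}\le C\E(g)^{1/2}+c^{1/2}|\nabla_eg^\flat|.$$
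Let $P_e:=\int_{B_e}\nabla g\cdot\nabla\chi_e\,d_r^\gamma$. Since $g=Jg^\flat+h$ on the support of $\nabla\chi_e$, the rescaled Lemma \ref{window} yields
$$|P_e-c\nabla_eg^\flat|\le\delta c^{1/2}\left[C\E(g)^{1/2}+c^{1/2}|\nabla_eg^\flat|\right].$$
As $|P_e|\le c^{1/2}\E(g)^{1/2}$ and $\delta\le\frac12$, this first gives $c^{1/2}|\nabla_eg^\flat|\lesssim\E(g)^{1/2}$, and then $|P_e-c\nabla_eg^\flat|\lesssim\delta c^{1/2}\E(g)^{1/2}$. Since $\fa(J\varphi,g)=\sum_ea_e\nabla_e\varphi\,\overline{P_e}$, we obtain \eqref{c2}.

\emph{Step 3: convergence of resolvents.} Fix $t>0$. Put $f_t:=(I+t^2L_G)^{-1}f$ and $g:=(I+t^2c^{-1}L)^{-1}Jf-Jf_t$. Then
$$\|g\|_H^2+t^2c^{-1}\fa(g,g)=\langle J(f-f_t),g\rangle_H-t^2c^{-1}\fa(Jf_t,g).$$
On the graph, $\langle f-f_t,g^\flat\rangle_G=t^2\fa_G(f_t,g^\flat)$. By \eqref{c1} and \eqref{c2}, the right side is therefore $o(1)(\|g\|_H+[c^{-1}\E(g)]^{1/2})$. Hence $\|g\|_H\to0$, and so
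$$\|Jf-(I+t^2c^{-1}L)^{-1}Jf\|_H\to\|f-f_t\|_G.$$
By Fatou's lemma, along any sequence $\delta\to0$,
$$\liminf c^{-1}\Sq_L(Jf)\ge\Sq_{L_G}(f)>K\E_G(f)=Kc^{-1}\E(Jf).$$
So $u:=Jf$ has the required property for small $\delta$.
\end{proof}

When $\gamma=1$, the walls can be cut off at no cost.

\begin{lemma}\label{dense}
If $\gamma=1$ in Proposition \ref{rooms}, then $C_c^\infty(\Omega)$ is dense in $\V$.
\end{lemma}

\begin{proof}
By truncation, bounded functions are dense in $\V$. Put $\eta_\varepsilon:=\min\{1,\log_+(d/\varepsilon^2)/\log(1/\varepsilon)\}$. Since $|\{d<t\}|\lesssim t$ for $t\le1$,
$$\int|\nabla\eta_\varepsilon|^2d\le\frac1{\log^2\varepsilon}\int_{\{\varepsilon^2<d<\varepsilon\}}\frac{dx}{d}\lesssim\frac1{\log(1/\varepsilon)}.$$
Thus $\eta_\varepsilon u\to u$ in $\V$ for bounded $u\in\V$. Each $\eta_\varepsilon u$ has compact support in $\Omega$ and can be mollified.
\end{proof}

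\subsection{Proof of Theorem \ref{counter}}\label{s33}

If the form domain were contained in $D(L^{1/2})$, the closed graph theorem and Lemma \ref{mc} would give $\Sq_L(u)\le C[\E(u)+\|u\|_H^2]$. So in each case it suffices to find functions $u_K$, $K\in\mathbb N$, with
\begin{equation}\label{goal}
\Sq_L(u_K)>K\E(u_K)\qquad\text{and}\qquad\|u_K\|_H^2\le\E(u_K).
\end{equation}
Shrinking a configuration by a factor $\lambda$ preserves the first inequality and multiplies $\|u\|_H^2/\E(u)$ by $\lambda^2$.

\begin{proof}[Proof of {\rm(iii)}]
Apply Proposition \ref{rooms} with $(\alpha,\gamma)=(0,0)$ for each $K$. Shrink the resulting sets so that \eqref{goal} holds and so that they fit disjointly into the unit ball. Let $\Omega$ be their union. The operator on $\Omega$ is the direct sum of the individual operators, so \eqref{goal} persists.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Let $q>2$ and $\tau:=1/(q-1)<1$. For any nonempty closed $Z\subset\mathbb G$, we claim that $w_Z:=\min\{1,\dist(\cdot,Z)\}$ belongs to $A_q$, with a constant depending only on $n$ and $q$. Indeed, $w_Z\ge\dist(\cdot,\mathbb G)$ gives
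\begin{equation}\label{neg}
\fint_Qw_Z^{-\tau}\lesssim\min\{1,\ell(Q)\}^{-\tau}.
\end{equation}
This proves the $A_q$ bound on $Q$ when $\sup_Qw_Z\le2\sqrt n\min\{1,\ell(Q)\}$. In the remaining case $\inf_Qw_Z\ge\frac12\sup_Qw_Z$, because $w_Z$ is $1$-Lipschitz.

Apply Proposition \ref{rooms} with $(\alpha,\gamma)=(1,1)$ for each $K$. Shrink and translate the configuration, together with $w_Z$, so that \eqref{goal} holds and the resulting weight $w_K$ equals $1$ outside $B(10Ke_1,1)$. Put $w:=\prod_Kw_K$. Let $a$ be the $K$th coefficient on the $K$th box and $1$ elsewhere.

A cube of diameter at most $1$ meets at most one of these balls, so the $A_q$ bound holds on it. On larger cubes it holds because $w\le1$ and, by \eqref{neg}, the means of $w^{-\tau}$ are bounded. So $w\in A_q$.

The weight $w$ is continuous and is positive off the closed null set formed by the walls, so the form is closable. The cutoffs in Lemma \ref{dense} show that smooth functions with compact support away from the walls are dense in the form domain. Hence the form domain is the direct sum of the spaces $\V$ of the boxes and of a space of functions vanishing on all boxes. The operator splits accordingly, and \eqref{goal} holds for it.
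\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Write $x=(x',x_n)$. For given $K$, apply Proposition \ref{rooms} in $\R^{n-1}$ with $(\alpha,\gamma)=(0,1)$. By Lemma \ref{dense} and Fatou's lemma, we may assume that $u\in C_c^\infty(\Omega)$.

\emph{Step 1: adding a variable.} Let $W$ be a continuous diagonal matrix weight on $\R^n$, and let $|\widetilde a-1|\le\kappa$. Call this pair \emph{$\varepsilon$-adapted} if, for some $h>0$,
\begin{equation}\label{adapt}
W^2=\diag(d+\varepsilon,\dots,d+\varepsilon,\varepsilon h^2)\quad\text{and}\quad\widetilde a=a(x')\qquad\text{on }\Pi\times(-h,h).
\end{equation}
Nothing is prescribed elsewhere. We mark the objects belonging to $-\dv(\widetilde aW^2\nabla\,\cdot)$ on $L^2(\R^n)$ by a tilde. Fix a real $\zeta\in C_c^\infty(-1,1)$ with $\|\zeta\|_{L^2}=1$, and put $\zeta_h:=h^{-1/2}\zeta(\cdot/h)$ and $\widetilde u:=u\otimes\zeta_h$. We claim that, for $\varepsilon$ small, every $\varepsilon$-adapted pair satisfies
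\begin{equation}\label{lift}
\Sq_{\widetilde L}(\widetilde u)>K\widetilde\E(\widetilde u).
\end{equation}

Take any sequence of adapted pairs with $\varepsilon\to0$. Clearly $\widetilde\E(\widetilde u)\to\E(u)$. Fix $t>0$ and $U\in C_c^\infty(\Omega)$, and put $g:=\widetilde R_t\widetilde u-U\otimes\zeta_h$. The function $g^\flat:=\int g\zeta_h\,dx_n$ lies in $\V$, with $\|g^\flat\|_H\le\|g\|_{L^2}$ and $\E(g^\flat)\le\widetilde\E(g)$. By \eqref{adapt} and the Cauchy--Schwarz inequality,
$$|\widetilde\fa(U\otimes\zeta_h,g)-\fa(U,g^\flat)|\le2\varepsilon^{1/2}\left(\|\nabla U\|_{L^2}+\|\zeta'\|_{L^2}\|U\|_{L^2}\right)\widetilde\E(g)^{1/2}.$$
Using the equations for both resolvents, we obtain
$$\|g\|_{L^2}^2+t^2\widetilde\fa(g,g)=\langle R_tu-U,g^\flat\rangle_H+t^2\fa(R_tu-U,g^\flat)+O(\varepsilon^{1/2})\widetilde\E(g)^{1/2}.$$
Thus $\limsup\|g\|_{L^2}\le C_t\|R_tu-U\|_\V$, and this is as small as we wish by Lemma \ref{dense}. It follows that $\|\widetilde u-\widetilde R_t\widetilde u\|_{L^2}\to\|u-R_tu\|_H$. Fatou's lemma now gives the claim. Fix $\varepsilon\in(0,1)$ for which \eqref{lift} holds.

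\emph{Step 2: an adapted weight with small oscillation.} Let $f\le\log2$ be a compactly supported Lipschitz function on $\R^{n-1}$ that equals $\log(d+\varepsilon)$ on $\Pi$. For $\eta\in(0,1)$, put
$$F(x):=f(x')\min\{1,\eta\log_+(\eta^2/|x_n|)\}\qquad\text{and}\qquad h:=\eta^2e^{-1/\eta}.$$
Then $F=f(x')$ for $|x_n|\le h$. The second factor of $F$ has BMO norm $O(\eta)$ and vanishes for $|x_n|\ge\eta^2$. So the mean oscillation of $F$ on a cube of side $\ell$ is at most $C_f(\ell+\eta)$, and also at most $C_f\eta^2/\ell$. Hence $\|F\|_{\rm BMO}\le2C_f\eta$, which is as small as we wish. Once $\eta$ is fixed, put
$$G(x):=\log(\varepsilon h^2)\min\{1,\eta'\log_+(R/|x|)\}.$$
Its BMO norm is as small as we wish when $\eta'$ is small, uniformly in $R$. Choose $R$ so large that $G=\log(\varepsilon h^2)$ on $\Pi\times(-h,h)$. Both $F$ and $G$ are continuous, compactly supported and at most $\log2$, and $W^2=\diag(e^F,\dots,e^F,e^G)$ satisfies \eqref{adapt}.

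\emph{Step 3: gluing.} Carry out Step 2 for every $K$, with $\|F_K\|_{\rm BMO}+\|G_K\|_{\rm BMO}\le2^{-K}\eta_0$. Shrink and translate the $K$th configuration so that $F_K$ and $G_K$ are supported in $B(10Ke_1,1)$ and the second inequality in \eqref{goal} holds. This does not affect BMO norms. Put
$$F:=\sum_KF_K,\qquad G:=\sum_KG_K,\qquad W^2:=\diag(e^F,\dots,e^F,e^G).$$
Let the coefficient be given by \eqref{adapt} on the $K$th slab and equal $1$ elsewhere. Since \eqref{lift} does not depend on what happens outside the slab, \eqref{goal} holds for every $K$. Finally,
$$\|W(x)W^{-1}(y)\|^2\le e^{|F(x)-F(y)|+|G(x)-G(y)|},$$
so the John--Nirenberg inequality gives $[W]_{\mathscr A_2}\le1+\kappa$ when $\eta_0$ is small.
\end{proof}

\end{document}
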